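\documentclass[12pt]{article}

\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand\A{{\mathbb A}}
\newcommand\Q{{\mathbb Q}}
\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathbb F}}
\newcommand\PP{{\mathbb P}}
\newcommand\D{{\mathcal D}}
\newcommand\OO{{\mathcal O}}
\newcommand\ZZ{{\mathcal Z}}
\newcommand\kk{{\bf k}}
\newcommand\spec{{\mathsf{Spec}\,}}

\newtheorem{lmm}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{rmk}{Remark}

\def\Pic{\operatorname{Pic}}
\def\Sym{\operatorname{Sym}}
\def\gr{\operatorname{gr}}

\title{Tangent bundles of $\D$-affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent\textbf{Abstract.}
We determine the smooth complete complex varieties on which the
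Beilinson--Bernstein localization theorem holds for some twist in
$\Pic\otimes\C$: they are exactly the varieties with nef and big tangent
bundle. In particular, every smooth complete $\D$-affine variety is a Fano
variety with nef tangent bundle. The conjecture that it must be a flag variety
follows in dimensions up to five, and is reduced in general to the
Campana--Peternell conjecture. The proof uses the center of the sheaf of
differential operators in finite characteristic.

\section{Introduction}

Our starting point is a folklore conjecture.

\begin{conj}\label{conj:flag}
A smooth projective $\D$-affine variety over $\C$ is a flag variety, that is,
the quotient $G/P$ of a semisimple group by a parabolic subgroup.
\end{conj}

A smooth variety $X$ is called $\D$-{\it affine} if taking global sections is
an equivalence between quasi-coherent left $\D_X$-modules and left modules
over the algebra $\Gamma(X,\D_X)$. A.~Beilinson and J.~Bernstein \cite{BB}
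proved that flag varieties have this property, and that they keep it when
$\D_X$ is twisted by a suitable weight. The conjecture is the converse of
their theorem.

The main result of this paper is Theorem \ref{thm:main}. It says that a smooth
complete variety is affine with respect to some twist of $\D_X$ by complex
powers of line bundles if and only if its tangent bundle is nef and big. Such
a variety is Fano, and its cotangent bundle is a symplectic resolution, as it
is for $G/P$. The new implication is ``only if''. The other one follows from
\cite{BPW}.

Combining this with known classification results we prove Conjecture
\ref{conj:flag} in dimensions $3$, $4$ and $5$, and for two classes of
varieties of arbitrary dimension (Theorem \ref{thm:cases}). We do {\it not}
prove Conjecture \ref{conj:flag} in all dimensions. What remains is a special
case of the Campana--Peternell conjecture, in which differential operators no
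longer appear (see Section \ref{sec:rest}).

The method comes from the paper \cite{BK} of A.~Belov-Kanel and M.~Kontsevich
on automorphisms of the Weyl algebra (see also Y.~Tsuchimoto \cite{Ts}).
Modulo a prime, differential operators form a finite module over their center,
and the center is the ring of functions on the cotangent bundle. This gives a
passage from operators to functions which works even for relations that
disappear on the level of principal symbols. In \cite{BK} it is applied to the
relations defining an automorphism. We apply it to the relations expressing
local vector fields through global differential operators.

\subsection{Earlier evidence: surfaces and toric varieties}

J.~F.~Thomsen \cite{Th} showed that the smooth projective $\D$-affine toric
varieties are the products of projective spaces. The work closest to ours is
that of A.~Langer \cite{La}. He proved that a smooth projective $\D$-affine
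variety over $\C$ is algebraically simply connected and uniruled, and that in
dimension two it is $\PP^2$ or $\PP^1\times\PP^1$. Rational surfaces were also
treated by D.~Rumynin \cite{Ru}. As far as we know, the conjecture was open in
every dimension $n\ge 3$, and it was not known in general whether such
varieties are rationally connected.

\section{The two halves of $\D$-affinity}\label{sec:halves}

Varieties are irreducible and separated. Let $X$ be a smooth variety over $\C$
of dimension $n\ge 1$. By a {\it chart} we mean an affine open subset $U$ with
an \'etale map $(x_1,\dots,x_n):U\to\A^n$. The dual vector fields are denoted
by $\partial_1,\dots,\partial_n$.

Let $\lambda=\sum_j\lambda_j[L_j]\in\Pic(X)\otimes\C$. Take a finite covering
of $X$ by charts on which the line bundles $L_j$ are trivialized. The sheaf
$\D_\lambda$ is obtained by gluing the sheaves of differential operators on
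these charts. On an intersection of two charts, where the $L_j$ have
transition functions $g_j$, the gluing automorphism fixes functions and acts
on vector fields by
\begin{equation}\label{eq:glue}
\theta\mapsto\theta+\sum_j\lambda_j\,\frac{\theta(g_j)}{g_j}\,\,.
\end{equation}
Thus $\D_0=\D_X$, and for integers $\lambda_j$ we get the differential
operators acting in $\bigotimes_j L_j^{\lambda_j}$. The sheaf $\D_\lambda$ is
filtered by order, with $\gr\D_\lambda=\Sym T_X$. Put
$$A:=\Gamma(X,\D_\lambda),\qquad
R:=\OO(T^*X)=\bigoplus_{m\ge 0}\Gamma(X,\Sym^mT_X)\,\,.$$

All $\D_\lambda$-modules will be left modules, quasi-coherent over $\OO_X$.
The variety $X$ is $\D_\lambda$-{\it affine} if
\begin{itemize}
\item[(E)] the functor $\Gamma(X,\cdot\,)$ is exact on $\D_\lambda$-modules;
\item[(F)] every nonzero $\D_\lambda$-module has a nonzero global section.
\end{itemize}
It is standard that these two conditions hold if and only if
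$\Gamma(X,\cdot\,)$ is an equivalence with the category of $A$-modules.

We draw one consequence from each of them. For subspaces $V,W$ of an algebra,
$V\cdot W$ denotes the linear span of the products $vw$. The first lemma is a
variant of a part of M.~Kashiwara's criterion for $\D$-affinity
\cite[\S1.4]{Kas}.

\begin{lmm}\label{lmm:gen}
If {\rm (E)} holds, then $\D_\lambda(U)=A\cdot\OO(U)$ for every affine open
subset $U\subset X$.
\end{lmm}

{\bf Proof}: Let $u:U\to X$ be the inclusion. Consider the morphism of left
$\D_\lambda$-modules
$$\D_\lambda\otimes_\C\OO(U)\to u_*(\D_\lambda|_U),\qquad
Q\otimes f\mapsto Qf\,\,.$$
Let $V\subset X$ be affine and open. Since $X$ is separated, $U\cap V$ is
affine and $\OO(U\cap V)=\OO(V)\cdot\OO(U)$. Since $\D_\lambda$ is
quasi-coherent also as a right $\OO_X$-module,
$$\D_\lambda(U\cap V)=\D_\lambda(V)\cdot\OO(U\cap V)
=\D_\lambda(V)\cdot\OO(U)\,\,.$$
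So the morphism is surjective, and by (E) it is surjective on global sections.
Global sections commute with direct sums, hence those of the source are
$A\otimes_\C\OO(U)$. $\Box$

\begin{lmm}\label{lmm:frac}
If {\rm (F)} holds, then the field of fractions of $R$ is the field of all
rational functions on $T^*X$.
\end{lmm}

{\bf Proof}: Let $u:U\to X$ be a nonempty affine open subset and let
$0\ne P\in\D_\lambda(U)$. The kernel of
$$\D_\lambda\to u_*(\D_\lambda|_U)/\D_\lambda,\qquad Q\mapsto QP$$
is a $\D_\lambda$-module which coincides with $\D_\lambda$ over $U$. By (F) it
has a global section $b\ne 0$. Then both $b$ and $a:=bP$ belong to $A$, and
the principal symbols satisfy $\sigma(P)=\sigma(a)/\sigma(b)$. Every nonzero
homogeneous element of $\OO(T^*U)$ is of the form $\sigma(P)$. $\Box$

\bigskip

Principal symbols are of no help with Lemma \ref{lmm:gen}. For example, in the
first Weyl algebra one has
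$$2\,\partial=\partial^2\cdot x-(x\partial^2)\cdot 1\,\,,$$
although the subalgebra generated by $\partial^2$ and $x\partial^2$ contains
no operator of order one. What we shall use instead is that the conclusion of
Lemma \ref{lmm:gen} follows from {\it finitely many} identities, by an
argument which is valid in any characteristic.

\begin{lmm}\label{lmm:ideal}
Let $B$ be an algebra over a field, generated by a subalgebra $O$ and by
elements $\partial_1,\dots,\partial_n$ such that $[\partial_i,O]\subset O$.
Let $A'\subset B$ be a subalgebra (all subalgebras contain $1$). If
$\partial_i\in A'\cdot O$ for all $i$, then $B=A'\cdot O$.
\end{lmm}

{\bf Proof}: For $a\in A'$ and $f\in O$ we have
$$af\,\partial_i=a\,\partial_i f-a\,[\partial_i,f]\in
A'\cdot(A'\cdot O)\cdot O+A'\cdot O=A'\cdot O\,\,.$$
Hence $A'\cdot O$ is a right ideal. It contains $1$. $\Box$

\section{Positive evidence: the tangent bundle}\label{sec:results}

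Let $\PP(T_X)$ be the variety of one-dimensional quotients of the tangent
spaces, and let $\zeta$ be the class of the tautological line bundle $\OO(1)$
on it. The bundle $T_X$ is {\it nef} if for every morphism $\nu:C\to X$ from a
smooth projective curve, every line bundle which is a quotient of $\nu^*T_X$
has nonnegative degree. For complete $X$ this means that $\zeta$ is nef, and
$T_X$ is called {\it big} if $\zeta$ is big.

\begin{thm}\label{thm:nef}
Let $X$ be a smooth variety over $\C$. If {\rm (E)} holds for some
$\lambda\in\Pic(X)\otimes\C$, then $T_X$ is nef.
\end{thm}

\begin{thm}\label{thm:main}
For a smooth complete variety $X$ over $\C$ the following conditions are
equivalent:
\begin{itemize}
\item[{\rm (a)}] $X$ is $\D_\lambda$-affine for some
$\lambda\in\Pic(X)\otimes\C$;
\item[{\rm (b)}] $T_X$ is nef and big;
\item[{\rm (c)}] $X$ is a Fano variety (in particular, it is projective), the
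algebra $R$ is finitely generated, and the morphism $\mu:T^*X\to\spec R$ is
projective and birational.
\end{itemize}
\end{thm}

We prove Theorem \ref{thm:nef} in Section \ref{sec:nef} and Theorem
\ref{thm:main} in Section \ref{sec:main}. They show that Conjecture
\ref{conj:flag} follows from a conjecture of F.~Campana and T.~Peternell
\cite{CP1}:

\begin{conj}\label{conj:cp}
A smooth Fano variety over $\C$ with nef tangent bundle is a flag variety.
\end{conj}

The known cases of Conjecture \ref{conj:cp} give unconditional results.

\begin{thm}\label{thm:cases}
Let $X$ be a smooth complete variety over $\C$ which is $\D$-affine, or more
generally $\D_\lambda$-affine for some $\lambda$. Then $X$ is a flag variety
in each of the following cases:
\begin{itemize}
\item $\dim X\le 5$;
\item the Picard number of $X$ is greater than $\dim X-5$;
\item $X$ is a complete intersection in a projective space.
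\end{itemize}
\end{thm}

{\bf Proof}: By Theorem \ref{thm:main}, $X$ is Fano and $T_X$ is nef.
Conjecture \ref{conj:cp} is proved in dimension at most three in \cite{CP1},
in dimension four in \cite{CP2,Mok,Hw}, in dimension five in \cite{Wa,Kan1},
and for Picard number greater than $\dim X-5$ in \cite{Kan2}. Finally, $X$ is
rationally connected because it is Fano, and $H^1(\PP^1,\nu^*T_X)=0$ for all
$\nu:\PP^1\to X$ because $T_X$ is nef. A smooth complete intersection with
these two properties is a flag variety \cite{Pa}. $\Box$

\section{Differential operators in finite characteristic}\label{sec:p}

In this section $X$ is smooth of dimension $n$ over an algebraically closed
field $\kk$ of characteristic $p>0$. Differential operators are taken without
divided powers, so that on a chart $U$ they form the algebra
$\bigoplus_\alpha\OO(U)\,\partial^\alpha$ with the usual commutation rules.
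The sheaf $\D_\lambda$ is defined by (\ref{eq:glue}), and we assume that
{\it all $\lambda_j$ belong to the prime field $\F_p$}.

\subsection{The center}

The following description is well known. For the affine space it is the one
used in \cite[Section 5.1]{BK}.

\begin{prop}\label{prop:center}
Let $\ZZ$ be the center of $\D_\lambda$. There is an isomorphism of sheaves of
rings $\iota:\Sym T_X\to\ZZ$ with $\iota(f)=f^p$ for $f\in\OO_X$. For every
chart $U$ of the covering, $\D_\lambda(U)$ is a free $\ZZ(U)$-module of rank
$p^{2n}$.
\end{prop}

{\bf Proof}: For $\lambda=0$ see \cite[Sections 1.3 and 2.2]{BMR}. On vector
fields one has $\iota(\theta)=\theta^p-\theta^{[p]}$, where $\theta^{[p]}$ is
the $p$-th iterate of the derivation $\theta$. On a chart the center is
$\OO(U)^p[\partial_1^p,\dots,\partial_n^p]$, and the monomials
$x^\beta\partial^\alpha$ with $0\le\alpha_i,\beta_i<p$ form a basis over it.

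In general, choose integers $m_j$ representing $\lambda_j\in\F_p$. The
automorphism (\ref{eq:glue}) is the conjugation by the invertible function
$\prod_j g_j^{m_j}$, so it is the identity on the center. Therefore the maps
$\iota$ defined on the charts agree on the intersections. $\Box$

\begin{lmm}\label{lmm:ch}
Every $a\in\Gamma(X,\D_\lambda)$ is a root of a monic polynomial of degree
$p^{2n}$ with coefficients in $\iota(\OO(T^*X))$.
\end{lmm}

{\bf Proof}: Left multiplication by $a$ is an endomorphism of the locally free
$\ZZ$-module $\D_\lambda$. Its characteristic polynomial does not depend on a
local basis, so its coefficients are global sections of $\ZZ$. Apply the
Cayley--Hamilton identity to the section $1$. $\Box$

\subsection{Global functions on the cotangent bundle}

We need the solution of the Kurosh problem for algebras of bounded degree, due
to N.~Jacobson, J.~Levitzki and I.~Kaplansky (see \cite[\S6.4]{He}):

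{\it If every element of a finitely generated associative algebra over a field
is a root of a monic polynomial of a fixed degree over this field, then the
algebra is finite-dimensional.}

Its use together with characteristic polynomials is a standard device of the
theory of rings with polynomial identities.

\begin{prop}\label{prop:line}
Let $U$ be a chart of the covering. Assume that
\begin{equation}\label{eq:cert}
\partial_i=\sum_{l=1}^r a_l f_{il}\quad\mbox{in }\D_\lambda(U),
\qquad 1\le i\le n\,\,,
\end{equation}
for some $a_l\in\Gamma(X,\D_\lambda)$ and $f_{il}\in\OO(U)$. Then for every
point $x\in U(\kk)$ and every line $\ell\subset T^*_xX$ there is a regular
function on $T^*X$ which is not constant on $\ell$.
\end{prop}

{\bf Proof}: Let $I\subset\ZZ(U)$ be the image under $\iota$ of the ideal of
$\ell$ in $\OO(T^*U)$, and put
$$B:=\D_\lambda(U)/I\,\D_\lambda(U)\,\,.$$
Since $\iota(\kk)=\kk$, the $\kk$-algebra $\ZZ(U)/I$ is a polynomial algebra
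in one variable. By Proposition \ref{prop:center}, $B$ is a free module of
rank $p^{2n}$ over it. In particular,
$$\dim_\kk B=\infty\,\,.$$

Let $O\subset B$ be the image of $\OO(U)$, and let $A'\subset B$ be the
$\kk$-subalgebra generated by the images of $a_1,\dots,a_r$. By
(\ref{eq:cert}) and Lemma \ref{lmm:ideal},
$$B=A'\cdot O\,\,.$$
The algebra $O$ is finite-dimensional, because $f^p\in I$ for every
$f\in\OO(U)$ vanishing at $x$.

Suppose now that all regular functions on $T^*X$ are constant on $\ell$. Then
the image of $\iota(\OO(T^*X))$ in $B$ is $\kk$. Every element of $A'$ is the
image of a global section of $\D_\lambda$. By Lemma \ref{lmm:ch}, it is a root
of a monic polynomial of degree $p^{2n}$ over $\kk$. By the theorem quoted
above, $A'$ is finite-dimensional. Then $A'\cdot O$ is finite-dimensional too,
which is a contradiction. $\Box$

\begin{rmk}
For $\lambda_j\notin\F_p$ the spectrum of the center is in general a twisted
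cotangent bundle, with twisting parameters $\lambda_j^p-\lambda_j$ (compare
\cite[Section 2.3]{BMR}). The next section needs the vector bundle $T^*X$
itself. This is why we shall choose the prime so that the twist falls into the
prime field.
\end{rmk}

\section{Nefness in characteristic zero}\label{sec:nef}

We return to varieties over $\C$. By Lemma \ref{lmm:gen}, condition (E) gives
identities of the form (\ref{eq:cert}) on every chart of the covering. So
Theorem \ref{thm:nef} follows from a more precise local statement.

\begin{prop}\label{prop:local}
Let $X$ be a smooth variety over $\C$, let $\lambda\in\Pic(X)\otimes\C$, and
let $U$ be a chart of the covering such that
$\partial_1,\dots,\partial_n\in A\cdot\OO(U)$. Let $\nu:C\to X$ be a morphism
from a smooth projective curve whose image meets $U$. Then every line bundle
$N$ which is a quotient of $\nu^*T_X$ has nonnegative degree.
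\end{prop}

{\bf Proof}: Assume that $\deg N<0$. Fix a point $c\in C$ with $\nu(c)\in U$,
and fix identities (\ref{eq:cert}).

{\bf First step: a model.} Consider the following data:
\begin{itemize}
\item $X$, its finite covering by charts, the transition functions of the
bundles $L_j$, and the numbers $\lambda_j$;
\item the sections $a_l$, the functions $f_{il}$, and the identities
(\ref{eq:cert});
\item $C$, the point $c\in\nu^{-1}(U)$, the morphism $\nu$, the line bundle
$N$, and the surjection $\nu^*T_X\to N$.
\end{itemize}
Each $a_l$ is a finite collection of differential operators on the charts,
subject to finitely many gluing conditions. Hence all these data are defined
over a finitely generated subring $S\subset\C$. Enlarging $S$, we may assume
that the models of $X$ and $C$ are smooth over $S$ with geometrically
irreducible fibers, that the model of $C$ is projective, that the coordinate
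maps of the charts are \'etale, and that $\nu^*T_X\to N$ is surjective over
$S$. The degree of $N$ is the same on all fibers.

{\bf Second step: a prime.} There exists a ring homomorphism $S\to\F_p$ for
some prime $p$. Indeed, the quotient of $S\otimes\Q$ by a maximal ideal is a
number field $K$. The image of $S$ in $K$ lies in $\OO_K[1/d]$ for some
integer $d\ge1$. The field $K$ has infinitely many primes of residue degree
one, and we take one which does not divide $d$.

Make the base change $S\to\F_p\subset\kk:=\overline{\F}_p$, and indicate it by
the subscript $\kk$. The images of the $\lambda_j$ lie in $\F_p$, and the
identities (\ref{eq:cert}) remain true. Thus Proposition \ref{prop:line}
applies to $X_\kk$.

{\bf Third step: a line.} Let $x:=\nu_\kk(c_\kk)\in U_\kk(\kk)$. The dual of
the fiber of $N_\kk$ at $c_\kk$ is a line $\ell\subset T^*_xX_\kk$ through the
origin. Take any regular function on $T^*X_\kk$,
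$$h=\sum_{m\ge 0}h_m,\qquad h_m\in\Gamma(X_\kk,\Sym^mT_{X_\kk})\,\,.$$
The restriction of $h_m$ to $\ell$ is the value at $c_\kk$ of the image of
$\nu_\kk^*h_m$ in $\Gamma(C_\kk,N_\kk^{\otimes m})$. For $m>0$ this space is
zero, because $\deg N_\kk<0$. Hence $h$ takes the constant value $h_0(x)$ on
$\ell$. This contradicts Proposition \ref{prop:line}. $\Box$

\bigskip

This proves Theorem \ref{thm:nef}. Observe that neither (E) nor (F) was needed
for $X_\kk$. Of the whole hypothesis, only the $n$ identities (\ref{eq:cert})
were reduced modulo $p$.

\section{The cotangent bundle as a symplectic resolution}\label{sec:main}

Now we prove Theorem \ref{thm:main}. Let $X$ be smooth and complete. The
variety $\PP(T_X)$ has dimension $2n-1$, its canonical class is $-n\zeta$, and
$R$ is the ring of sections of the multiples of $\zeta$.

\subsection{From localization to positivity}

Assume (a). The bundle $T_X$ is nef by Theorem \ref{thm:nef}. By Lemma
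\ref{lmm:frac} the ring $R$ has transcendence degree $2n$. So $\zeta$ has
Iitaka dimension $2n-1$, that is, $T_X$ is big. This gives (b).

(In a different setting, bigness of $T_X$ was deduced from symbols of
differential operators by J.-C.~Hsiao \cite{Hs}.)

\subsection{From positivity to the resolution}

The implication (b)$\Rightarrow$(c) is known, compare \cite{SW}. We recall the
argument, which rests on three results.
\begin{itemize}
\item If $H$ is a nef divisor on a smooth complete variety with canonical
class $K$, and $H-K$ is nef and big, then all large multiples of $H$ are free
of base points \cite[Theorem 3.3]{KM}.
\item A Moishezon manifold with nef tangent bundle is projective
\cite[Corollary 1.6]{De}. Nefness is understood there in the analytic sense,
and holds whenever a positive multiple of $\zeta$ is free of base points.
\item A projective manifold with nef tangent bundle is either Fano or has
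$\chi(\OO)=0$ \cite[Proposition 3.10]{DPS}.
\end{itemize}

Assume (b). The first result applies to $H=\zeta$, since $H-K=(n+1)\zeta$. So
a multiple of $\zeta$ is free of base points, and hence $R$ is finitely
generated. By the second result $X$ is projective. The Kawamata--Viehweg
vanishing theorem on $\PP(T_X)$ gives
\begin{equation}\label{eq:van}
H^i(X,\Sym^mT_X)=0\qquad\mbox{for }i>0,\ m\ge 0\,\,.
\end{equation}
In particular $\chi(\OO_X)=1$, and $X$ is Fano by the third result.

The common zero set of the homogeneous elements of $R$ of positive degree is
the zero section of $T^*X$. So for a chart $U$, the ideal which they generate
in $\OO(T^*U)$ contains all homogeneous elements of large degree. By induction
on the degree, $\OO(T^*U)$ is a finite module over $\OO(U)\otimes R$. Thus
$T^*X\to X\times\spec R$ is finite, and $\mu$ is projective. By the definition
of $R$ we have $\mu_*\OO_{T^*X}=\OO_{\spec R}$, so $\mu$ is surjective with
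connected fibers. As $T_X$ is big, $\dim\spec R=2n$, and $\mu$ is birational.
This gives (c).

\subsection{The inverse implication}

Condition (c) says that $T^*X$, with the dilation of the fibers, is a conical
symplectic resolution in the sense of T.~Braden, N.~Proudfoot and B.~Webster.
They prove \cite[Corollary B.1]{BPW} that on such a resolution, for any period
and any ample class $\eta$, the quantization whose period is shifted by
$k\eta$ satisfies abelian localization for all large integers $k$. For a
cotangent bundle, they identify the quantizations with sheaves of twisted
differential operators, and good equivariant modules with coherent modules
over these sheaves \cite[Section 4.1]{BPW}.

Start from the period of $\D_X$, and take for $\eta$ the pullback of an ample
class on $X$. We get $\lambda\in\Pic(X)$ such that $\Gamma(X,\cdot\,)$ is an
equivalence between coherent $\D_\lambda$-modules and finitely generated
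$A$-modules. Every $\D_\lambda$-module is the filtered union of its coherent
submodules, and $\Gamma(X,\cdot\,)$ commutes with such unions. Hence (E) and
(F) hold, which is (a). The proof of Theorem \ref{thm:main} is complete.
$\Box$

\subsection{Further properties shared with flag varieties}

The next statement holds in every dimension.

\begin{cor}
Let $X$ be a smooth complete $\D_\lambda$-affine variety over $\C$. Then
\begin{itemize}
\item $X$ is projective and rationally connected, and $H^1(X,T_X)=0$;
\item $\gr A=R$, and the algebra $A$ is finitely generated;
\item $H^i(X,\Omega_X^j)=0$ for $i\ne j$.
\end{itemize}
\end{cor}

{\bf Proof}: The first item follows from (c) and (\ref{eq:van}). By
(\ref{eq:van}) and induction, the terms of the order filtration of
$\D_\lambda$ have no first cohomology. Hence $\gr A=R$, and this algebra is
finitely generated. Finally, $X$ is the reduced fiber of $\mu$ over the
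vertex. By a theorem of D.~Kaledin \cite[Theorem 2.12]{Kal}, a fiber of a
projective symplectic resolution has no odd cohomology, and its cohomology in
degree $2i$ is of Hodge type $(i,i)$. $\Box$

\section{On the remaining part of the conjecture}\label{sec:rest}

The theorem of Beilinson and Bernstein allows twists, so it is natural to
allow them in its converse.

\begin{conj}\label{conj:twist}
A smooth complete variety over $\C$ which is $\D_\lambda$-affine for some
$\lambda\in\Pic(X)\otimes\C$ is a flag variety.
\end{conj}

By Theorem \ref{thm:main}, Conjecture \ref{conj:twist} is {\it equivalent} to
Conjecture \ref{conj:cp} for varieties with big tangent bundle. We do not know
whether Conjecture \ref{conj:flag} is equivalent to it as well. This would
follow from a positive answer to the question:

{\it If $T_X$ is nef and big, can one take $\lambda=0$ in Theorem
\ref{thm:main}?}

There is also a notion of $\D$-affinity over a field of characteristic $p$,
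defined with Grothendieck's differential operators. It behaves differently,
since some flag varieties are not $\D$-affine in that sense (see \cite{KL},
and \cite{La,Ra} for quadrics). Our argument does not apply to it, because
once divided powers are allowed the center no longer contains the functions on
the cotangent bundle.

\end{document}
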